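# Frobenius–Schur indicators and Schur indices of finite groups of Lie type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Frobenius–Schur indicator of every irreducible character of $G(\mathbb F_q)$, for every connected reductive group $G$ and every $q$, in terms of the Jordan decomposition. For unitary groups the answer is a parity condition on 2-cores. We also prove the conjecture that the irreducible characters of the finite groups of Lie type attached to simple algebraic groups have Schur index at most 2.

## 1. Introduction

Write $\nu(\chi)=|\Gamma|^{-1}\sum_g\chi(g^2)$ for the indicator of an irreducible character $\chi$ of a finite group $\Gamma$, and $m(\chi)$ for its Schur index over $\mathbb Q$.

### Previous results

Thiem and Vinroot [ThV] used the characteristic map to show that all indicators of $U_n(q)$ twisted by transpose-inverse equal 1. They described the extensions of each $\chi$ to $U_n(q).2$ in terms of $\nu(\chi)$, which they left undetermined.

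The main known cases of the indicator problem are:

- linear groups (Gow [Go2], Turull [T2]);
- symplectic and orthogonal groups (Gow [Go3] for odd $q$, Vinroot for even $q$, see [V2]);
- regular and semisimple characters, for connected centre (Prasad [P], Vinroot [V1]);
- unipotent characters (Ohmori [O1], Lusztig [L5], Geck [Ge1]);
- the small exceptional groups and, by computer, $F_4(q)$, $E_7(q)_{\rm ad}$ and $E_8(q)$ (see Trefethen–Vinroot [TrV]).

I know of no previous complete answer for unitary groups, spin groups, $E_6$, ${}^2E_6$, or simply connected $E_7$.

The conjecture $m(\chi)\le 2$ grew out of work of Feit, Gow and Ohmori, and is recorded in [Ge2, V1, TrV]. It was known for many classical groups [Go2], for unipotent characters [Ge2, O3], and for $F_4(q)$ and smaller exceptional groups [TrV]. Ohmori [O2] announced bounds for exceptional groups using generalized Gelfand–Graev characters, a method that restricts the characteristic.

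### New results

Let $G$ be connected reductive over $\overline{\mathbb F}_p$, with Frobenius map $F$ for an $\mathbb F_q$-structure and dual group $G^*$. Put
$$\zeta=\prod_{\alpha>0}\alpha^\vee(-1)\in Z(G)^F ,$$
and let $\omega_\chi$ denote the central character of $\chi$.

Suppose first that $Z(G)$ is connected. The Jordan decomposition [L2], normalized as in [DM1, Theorem 7.1], writes each irreducible character as $\chi_{s,\psi}$. Here $s\in G^{*F}$ is semisimple, $H=C_{G^*}(s)$ is connected, and $\psi$ is a unipotent character of $H^F$.

Let $\lambda$ be a linear character of $G^F/[G,G]^F$, corresponding to $z\in Z(G^*)^{\circ F}$. Define
$$\nu_\lambda(\chi)=\frac1{|G^F|}\sum_{g\in G^F}\chi(g^2)\lambda(g)^{-1},\qquad D=\{h\in G^*: hsh^{-1}=zs^{-1}\}.$$
The ordinary indicator is the case $\lambda=1$, $z=1$. If $D$ is nonempty, it is a coset of $H$ with $D^2\subset H$, and we attach two kinds of data to it.

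First, choose a maximal torus of $H$ and an element $w$ of its Weyl group in $G^*$ with $w^2=1$ and $w(s)=zs^{-1}$. An element of $D$ stabilizing the torus and a Borel subgroup of $H$ containing it gives such a $w$. Put
$$r=\#\{\text{pairs of roots }\pm\alpha\text{ of }G^*:\ w\alpha=\alpha,\ \alpha(s)\ne1\}.$$
For even $q$ we have $r=0$.

Second, $D$ induces a pinned automorphism $\iota$ of $H_{\rm ad}$ that commutes with $F$ and has $\iota^2=1$. Decompose $H_{\rm ad}=\prod H_j$ into minimal factors stable under $F$ and $\iota$, and write $\psi=\boxtimes\psi_j$. Let $k=k(\psi_j)$ be the semisimple $\mathbb F_q$-rank of the Levi subgroup in the cuspidal support of $\psi_j$. Define signs $\eta_j$ as follows.

| Case | Action of $\iota$ on $H_j$ | $\eta_j$ |
|---|---|---|
| (a) | trivial | $(-1)^k$ |
| (b) | nontrivial, stabilizing each simple factor | $1$ |
| (c) | moves the simple factors, which form one $F$-orbit | $1$ in type $A$; $(-1)^{k/2}$ in type $C$; $(-1)^{k/4}$ in type $D$ |
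| (d) | exchanges two $F$-orbits of simple factors | $1$ |

We will see that no other types occur in (c).

**Theorem A.** *Let $Z(G)$ be connected and $\chi=\chi_{s,\psi}$. Then $\nu_\lambda(\chi)=0$ unless ${}^h\psi=\bar\psi$ for some $h\in D^F$. In that case*
$$\nu_\lambda(\chi)=\omega_\chi(\zeta)\,(-1)^{r(q-1)/2}\,\frac1{|H^F|}\sum_{h\in D^F}\psi(h^2)=\omega_\chi(\zeta)\,(-1)^{r(q-1)/2}\prod_j\eta_j .$$

*For arbitrary $G$, take a regular embedding $G\subset\tilde G$ and an irreducible character $\tilde\chi$ above $\chi$. If the restriction of $\tilde\chi$ to $G^F$ has $c$ constituents, then*
$$\nu(\chi)=\frac1c\sum_{\lambda\in{\rm Irr}(\tilde G^F/G^F)}\nu_\lambda(\tilde\chi).$$

In [ThV] the characters of $U_n(q)$ are labelled by partition-valued functions $\boldsymbol\lambda$ on Frobenius orbits $\varphi$ of multiplicative characters. The character $\chi^{\boldsymbol\lambda}$ is real exactly when $\boldsymbol\lambda(\varphi^{-1})=\boldsymbol\lambda(\varphi)$ for all $\varphi$.

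**Corollary A1.** *If $\chi^{\boldsymbol\lambda}$ is real, then*
$$\nu(\chi^{\boldsymbol\lambda})=(-1)^{\lfloor c/2\rfloor},$$
*where $c$ is the total size of the 2-cores of the partitions $\boldsymbol\lambda(\varphi)$ with $\varphi^2=1$.*

**Corollary A2.** *If $G$ is semisimple and $-1$ lies in its Weyl group, then every real $\chi\in{\rm Irr}(G^F)$ has $\nu(\chi)=\omega_\chi(\zeta)$. This includes ${\rm Spin}_{2n+1}(q)$, ${\rm Spin}^\pm_{4n}(q)$ and $E_7(q)_{\rm sc}$.*

**Theorem B.** *Let $G$ be a simple algebraic group of any isogeny type and $F$ any Steinberg endomorphism. Then $m(\chi)\le2$ for all $\chi\in{\rm Irr}(G^F)$.*

With [T1] and the classification, Theorem B gives the bound 2 for all but finitely many finite quasisimple groups. We do not treat the exceptional covering groups, and we do not decide in general between $m=1$ and $m=2$.

To prove Theorem A we compute the indicator of every Deligne–Lusztig character (§2) and compare the answers for $G$ and $H$ (§3). A positivity argument (§§4–5) then recovers the individual indicators, even though Deligne–Lusztig characters do not span the class functions. Theorem B is proved separately in §6. For standard facts we refer to [DM2, GM2].

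## 2. The indicator of a Deligne–Lusztig character

In this section $G$ is the reductive identity component of an algebraic group with Frobenius map $F$. Let $D$ be any $F$-stable component with $D^2\subset G$, possibly $G$ itself. For a class function $f$ on $G^F$ put
$$\nu_D(f)=|G^F|^{-1}\sum_{g\in D^F}f(g^2).$$

Suppose $V$ affords an irreducible character $\chi$, and fix $g\in D^F$. Then $\nu_D(\chi)$ is the trace of $v\otimes v'\mapsto g^2v'\otimes v$ on the invariants of the operators $gxg^{-1}\otimes x$, for $x\in G^F$. Hence it is $\pm1$ if ${}^g\chi=\bar\chi$, and 0 otherwise.

Let $T$ be an $F$-stable maximal torus with root system $\Phi$. Let $I_D(T)$ be the set of $w\in(N_D(T)/T)^F$ with $w^2=1$. For a set $\Psi$ of roots stable under $F$ and $-1$, let $e(\Psi)$ be the sign of the permutation $F$ of $\Psi$. For any positive system,
$$e(\Psi)=(-1)^{\#\{\alpha\in\Psi:\ \alpha>0,\ F\alpha<0\}}.$$
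In particular $e(\Phi)=\varepsilon_G\varepsilon_T$, where $\varepsilon_G=(-1)^{\mathbb F_q\text{-rank}(G)}$.

Write $\Psi^{\pm w}=\{\alpha\in\Psi:w\alpha=\pm\alpha\}$. If $w\in I_D(T)$ stabilizes $\Psi$, then
$$e(\Psi)=e(\Psi^w)\,e(\Psi^{-w}).\tag{1}$$
Indeed, a Klein four-group acts freely on the remaining roots through $w$ and $-1$, and a permutation commuting with such an action is even.

**Theorem 2.1.** *For every character $\theta$ of $T^F$,*
$$\nu_D(R_T^G\theta)=\sum_{w\in I_D(T),\ {}^w\theta=\theta^{-1}}e(\Phi^{-w})\,\theta(\dot w^2),$$
*where $\dot w$ is any $F$-fixed representative of $w$.*

For $D=G$ and $\theta=1$, this identity was obtained case by case by Lusztig–Vogan [LV] and Geck–Malle [GM1], building on Kottwitz's work. The general formula is an analogue of Lusztig's formula for symmetric spaces [L4]. Our proof begins with the torus action of [DL, §6].

We use the standard properties of the Lefschetz number $\mathcal L(\gamma,Y)$ of a finite-order automorphism on compactly supported cohomology [DM2, Chapter 10], including the following.

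- If a torus $S$ acts on an affine variety $Y$ and commutes with $\gamma$, then $\mathcal L(\gamma,Y)=\mathcal L(\gamma,Y^S)$.
- If the $p'$-part of $\gamma$ has no fixed point, then $\mathcal L(\gamma,Y)=0$.
- If $F$ commutes with $\gamma$, then $\mathcal L(\gamma,Y)=-\lim_{x\to\infty}\sum_{m\ge1}|Y^{\gamma F^m}|x^m$.

*Proof.* **Step 1: a geometric expression.** Choose a Borel subgroup $B=TU$. Let $X\subset G$ and $X'\subset D$ be defined by the condition $x^{-1}F(x)\in FU$. For $g\in D^F$ and $t\in T^F$, the Künneth formula gives
$$\mathcal L\big(x\mapsto g^2xt,\ X\big)=\mathcal L\big((x,x')\mapsto(gx't,gx),\ X\times X'\big).$$
Averaging over $g$ passes to the quotient $\Sigma=G^F\backslash(X\times X')$. In the coordinates $u=x^{-1}F(x)$, $u'=x'^{-1}F(x')$, $y=x^{-1}x'$,
$$\Sigma=\{(u,u',y)\in FU\times FU\times D:\ uF(y)=yu'\}.$$

Put $\tau(u,u',y)=(u',u,y^{-1})$. Let $(a,b)\in T^F\times T^F$ act by $(a^{-1}ua,\,b^{-1}u'b,\,a^{-1}yb)$. The automorphism induced on $\Sigma$ is $\gamma_t=(t,1)\tau$.

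Partition $\Sigma$ into pieces $\Sigma_w$ by the condition $y\in BwB$, for $w\in N_D(T)/T$. Since $\gamma_t\Sigma_w=\Sigma_{w^{-1}}$,
$$\nu_D(R_T^G\theta)=\sum_{w^2=1}\frac1{|T^F|}\sum_{t\in T^F}\theta(t)^{-1}f_w(t),\qquad f_w(t)=\mathcal L(\gamma_t,\Sigma_w).\tag{2}$$

**Step 2: only $F$-fixed $w$ contribute.** Consider the affine variety
$$Z_w=\{(u,u',v,v',n)\in(FU)^2\times U^2\times wT:\ v^{-1}uF(n)=nv'^{-1}u'\}.$$
It maps onto $\Sigma_w$ by $(uF(v)^{-1},\,u'F(v')^{-1},\,vnv'^{-1})$, with affine spaces as fibres. The map $\tau$ lifts to $(u',u,v',v,n^{-1})$. The action of $T^F\times T^F$ lifts and extends to
$$\mathcal T=\{(a,b)\in T\times T:\ a^{-1}F(a)=F(w)(b^{-1}F(b))\}.$$
Here $a$ conjugates $u,v$, while $b$ conjugates $u',v'$, and $n\mapsto a^{-1}nb$.

The torus $S=\{a\in T:a^{-1}F(a)\in T^{F(w)}\}^\circ$ embeds diagonally in $\mathcal T$ and commutes with $\gamma_t$. Thus $f_w(t)=\mathcal L(\gamma_t,Z_w^S)$.

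Suppose $Z_w^S\neq\emptyset$. The coordinate $n$ shows that $S\subset T^w$, so $S=(T^w)^\circ$ by dimension. For $a\in S$, both $F(a)$ and $a^{-1}F(a)$ then lie in $(T^{F(w)})^\circ=F(S)$. Hence $S=F(S)$.

The orthogonal involutions $w$ and $F(w)$ of the cocharacter space therefore have the same fixed space, so they act identically. They lie in the same coset of the Weyl group, so $F(w)=w$. We assume this from now on.

**Step 3: dependence on $t$.** The set $C=\{n_0^2:n_0\in(wT)^F\}$ is one coset of the group $N=\{a\,w(a):a\in T^F\}$. We claim that $f_w$ is constant on $C^{-1}$ and zero elsewhere.

The connected subgroup $\{(w(b),b):b\in T\}$ of $\mathcal T$ acts trivially on cohomology. For $b\in T^F$, the element $(w(b),b)\gamma_t$ is conjugate to $\gamma_{tbw(b)}$. So $f_w$ is $N$-invariant.

Let $M$ be the derived group of $C_G(S)$. Its root system is $\Phi^{-w}$, so $w$ inverts the $F$-stable torus $T_1=T\cap M$. At a point of $Z_w^S$, all of $u,u',v,v'$ lie in $M$, and the defining equation gives $F(n)\in T_1n$. By Lang's theorem, $n\in T_1n_0$ for some $n_0\in(wT)^F$. Then $n^2=n_0^2\in C$.

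Suppose $f_w(t)\ne0$. If $p$ is odd, $\gamma_t$ has order prime to $p$, so it has a fixed point in $Z_w^S$. At that point $t^{-1}=n^2\in C$.

If $p=2$, then $\gamma_t^2=(t,t)$ has a fixed point, so $w(t)=t$. Also, $\gamma_t$ stabilizes one of the finitely many nonempty fibres of $n\mapsto T_1n$, and on that fibre $tn^2\in T_1$. Thus $w$ both fixes and inverts $tn^2$. In characteristic 2 this forces $tn^2=1$. The claim follows.

The $w$-term of (2) therefore vanishes unless ${}^w\theta=\theta^{-1}$. In that case it equals $c_w\theta(\dot w^2)$, where $c_w=|T^F|^{-1}\sum_tf_w(t)$. It remains to prove that $c_w=e(\Phi^{-w})$.

**Step 4: a point count.** Let $W$ be the abstract Weyl group, and let $\iota$ be the automorphism of the based root system induced by $D$. Put $v={\rm pos}(B,FB)$, and let $X_v$ be the variety of Borel subgroups $B_1$ with ${\rm pos}(B_1,FB_1)=v$.

The maps $X/T^F\to X_v$ and $X'/T^F\to X_{\iota(v)}$ have affine spaces as fibres. So $c_w$ is the average over $g\in D^F$ of the Lefschetz number of $(B_1,B_2)\mapsto({}^gB_2,{}^gB_1)$ on
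$$\{(B_1,B_2)\in X_v\times X_{\iota(v)}:\ {\rm pos}(B_1,B_2)={\rm pos}(B,{}^wB)\}.$$

Put $y={\rm pos}(B,{}^wB)\,\iota\in W\iota$. When $B$ is used to identify the abstract roots with $\Phi$, the element $y$ acts as $w$. Take $m$ such that $F^m$ acts trivially on $W$, and put $Q=q^m$. For $g\in D$ and the Frobenius map $F_1=gF^m$, define
$$O_y(F_1)=\{B_1:\ F_1^2B_1=B_1,\ {\rm pos}(B_1,F_1B_1)\,\iota=y\}.$$
The averaged number of fixed points that computes $c_w$ is
$$N_m=|G^F|^{-1}\sum_{g\in D^F}|X_v\cap O_y(gF^m)|.$$
We show that $N_m=P(Q)$ for a polynomial $P$ independent of $m$. The limit formula then gives $c_w=P(1)$.

Fix $F_1=g_1F^m$ with $g_1\in D^F$. We use Shintani descent. Consider the $G$-conjugacy classes of commuting pairs $(aF,bF_1)$ with $a,b\in G$, each weighted by the inverse order of its stabilizer. Lang's theorem lets us normalize either $a=1$ or $b=1$. Comparing the two normalizations gives
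$$N_m=|G^{F_1}|^{-1}\sum_{a\in G^{F_1}}\#\{B_1\in O_y(F_1):\ {\rm pos}(B_1,{}^aFB_1)=v\}.$$
By Lang's theorem again, $O_y=O_y(F_1)$ is a single $G^{F_1}$-orbit. Also $F$ maps it bijectively onto $O_{F(y)}$. Hence, for any fixed $B_1\in O_y$,
$$N_m=\#\{B_2\in O_{F(y)}:\ {\rm pos}(B_1,B_2)=v\}.$$

We count these $B_2$ by galleries along a reduced word $v=\sigma_1\cdots\sigma_l$. Let $\sigma$ be a simple reflection with root $\alpha$. The $Q^2$ Borel subgroups that are $F_1^2$-stable and $\sigma$-adjacent to a given point of $O_x$ are distributed as follows.

| Condition | Distribution |
|---|---|
| $x\alpha\ne\pm\alpha$, $x\alpha>0$ | $Q^2$ in $O_{\sigma x\sigma}$ |
| $x\alpha\ne\pm\alpha$, $x\alpha<0$ | $1$ in $O_{\sigma x\sigma}$, and $Q^2-1$ in $O_x$ |
| $x\alpha=\alpha$ | $Q$ in $O_x$, and $Q^2-Q$ in $O_{\sigma x}$ |
| $x\alpha=-\alpha$ | $Q^2-Q-1$ in $O_x$, and $Q+1$ in $O_{\sigma x}$ |

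These are the structure constants of the Lusztig–Vogan module [LV]. To check them, compare the $\sigma$-line of Borel subgroups through the given point with its image under $F_1$. In the first two cases exactly one point of the line has the shorter relative position. In the last two cases projection identifies the two lines, and the shorter position occurs at the $Q+1$ points fixed by the resulting Frobenius map.

Thus $N_m$ is a polynomial in $Q$. At $Q=1$, no step of nonzero weight raises the dimension of the $(-1)$-eigenspace of $x$. Since $y$ and $F(y)$ have the same such dimension, only the path of successive conjugations contributes. It ends at $v^{-1}yv$, which equals $F(y)$ because $F(w)=w$.

The $i$-th step of this path has weight $-1$ if $y$ negates $\sigma_1\cdots\sigma_{i-1}\alpha_i$, and weight 1 otherwise. These $l$ roots are exactly those that are positive for $B$ and negative for $FB$. Hence $P(1)=e(\Phi^{-w})$. ∎

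## 3. Comparison with the centralizer

Return to the notation of Theorem A, with $Z(G)$ connected.

**Lemma 3.1.** *Each $w\in I_G(T)$ has a representative $\dot w\in[G,G]^F$ with*
$$\dot w^2=\zeta\prod_{\alpha\in\Phi^w/\pm}\alpha^\vee(-1).$$

*Proof.* Choose a positive system in which $w$ changes the sign of every root outside $\Phi^w$. A small perturbation of a generic vector in the $(-1)$-eigenspace of $w$ defines one.

Conjugate $T$ and this positive system to an $F$-stable pinned Borel pair, with Tits representatives $n_x$. By Lang's theorem we may arrange that the Frobenius map becomes $n_vF$ for some $v$. Its permutation $\phi=vF$ of the roots commutes with $w$. By [LS, Lemma 2.1.A],
$$n_an_b=\Big(\prod_{\alpha>0,\ a^{-1}\alpha<0,\ (ab)^{-1}\alpha>0}\alpha^\vee(-1)\Big)n_{ab}.$$

For both $(a,b)=(v,F(w))$ and $(a,b)=(w,v)$, the product runs over the roots $\alpha>0$ with $\alpha\notin\Phi^w$ and $\phi^{-1}\alpha<0$. Hence $n_vF(n_w)=n_wn_v$, so $n_w$ is fixed by the Frobenius map. For $(a,b)=(w,w)$ the product runs over all positive roots outside $\Phi^w$, which gives the stated square. ∎

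**Proposition 3.2.** *Let $(T,\theta)$ be dual to $(T^*,s)$, and suppose $D\ne\emptyset$. The parity of $r$ is independent of all choices, and*
$$\nu_\lambda(R_T^G\theta)=\kappa\,\varepsilon_G\varepsilon_H\,\nu_D(R_{T^*}^H1),\qquad \kappa=\theta(\zeta)(-1)^{r(q-1)/2}.$$

*Proof.* Put $A=G/[G,G]$, and let $\sigma$ be the involution $(g,a)\mapsto(g,\bar ga^{-1})$ of $G\times A$. Then $((g,a)\sigma)^2=(g^2,\bar g)$. Apply Theorem 2.1 to the component $(G\times A)\sigma$ and the character $\theta\boxtimes\lambda^{-1}$. With the representatives of Lemma 3.1 we get
$$\nu_\lambda(R_T^G\theta)=\sum_{w\in I_G(T),\ \theta\cdot{}^w\theta=\lambda|_{T^F}}e(\Phi^{-w})\,\theta(\dot w^2).\tag{3}$$

Identify each root of $G$ with the corresponding root of $G^*$. This preserves the signs $e$. The index set of (3) becomes $I_D(T^*)$, formed for the group $H$. Let $\Phi_s$ be the root system of $H$, and put $\Psi=\Phi\setminus\Phi_s$. We claim that
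$$\theta(\dot w^2)=\kappa\,e(\Psi^w).\tag{4}$$

Every $\alpha\in\Phi^w$ has $\alpha(s)=\pm1$. For even $q$, both sides of (4) are therefore 1.

For odd $q$, let $\Omega\subset\Phi^w$ be an orbit of $\langle F,-1\rangle$, of size $2d$. Its coroots define an $F$-equivariant map to $T$ from a $d$-dimensional torus. The rational points of this torus form a cyclic group of order $q^d-e(\Omega)$, whose element of order 2 maps to $\prod_{\Omega/\pm}\alpha^\vee(-1)$.

By duality, $\theta$ pulls back to the trivial character of this cyclic group if $\Omega\subset\Phi_s$, and to the quadratic character if $\Omega\subset\Psi$. In the latter case its value on the element of order 2 is
$$(-1)^{(q^d-e(\Omega))/2}=e(\Omega)(-1)^{d(q-1)/2}.$$
Multiplying over all $\Omega$ proves (4), with $r$ computed from $w$.

Next, $(-1)^r$ is the sign of the permutation $-w$ of the set $\{\alpha\in\Psi:\alpha(s)=-1\}$. A reflection in a root of $\Phi_s$ negates no element of this set, so it acts as an even permutation. Hence $(-1)^r$ does not depend on $w$. It does not depend on the torus either, because the maximal tori of $H$ are conjugate.

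Finally, (1) and (4) give
$$e(\Phi^{-w})\theta(\dot w^2)=\kappa\,e(\Phi_s^{-w})\,e(\Psi)=\kappa\,\varepsilon_G\varepsilon_H\,e(\Phi_s^{-w}).$$
Sum over $w$ and apply Theorem 2.1 to $(H,D)$. ∎

## 4. Unipotent characters and positivity

A class function is *uniform* if it is a linear combination of Deligne–Lusztig characters. Write $\eta(\psi)=\prod_j\eta_j$.

**Proposition 4.1.** *Every unipotent character $\psi$ of $H^F$ has $\nu_D(\psi)\in\{0,\eta(\psi)\}$. Moreover, there is a uniform unipotent class function $f$ such that $\eta(\psi)\langle f,\psi\rangle>0$ for all unipotent $\psi$.*

*Proof.* Pullback from $H_{\rm ad}^F$ is an equivariant bijection on unipotent characters. By the trace description at the start of §2, we may replace $(H,D)$ by $(H_{\rm ad},H_{\rm ad}\iota)$. Both assertions are multiplicative, so we treat one factor $H_j$. In cases (a) and (b), restriction of scalars lets us assume that it is simple.

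The function $\rho=\sum_\psi\psi(1)\psi$ is uniform. Alvis–Curtis duality ${\rm AC}$ sends $R_T^H1$ to $\varepsilon_H\varepsilon_TR_T^H1$. It sends $\psi$ to $(-1)^{k(\psi)}$ times a character in the same Harish-Chandra series.

**Case (a).** By [O1, L5, Ge1], a real unipotent character has indicator $-1$ exactly when its cuspidal support has type ${}^2A_{c-1}$ with $\lfloor c/2\rfloor$ odd. The only other cuspidal support of odd rank is $E_7$, whose series contain no real characters. So every real $\psi$ satisfies
$$\nu(\psi)=(-1)^{k(\psi)}.\tag{5}$$
Take $f={\rm AC}(\rho)$.

**Case (b).** Take $f=\rho$. We must show that $\nu_D(\psi)\ge0$.

In type $D_n$, every irreducible character of $O_{2n}^\pm(q)$ has indicator 1 [Go3, V2]. So $\nu(\psi)+\nu_D(\psi)=\nu({\rm Ind}\,\psi)\ge1$, as required.

In types $A_n$ and $E_6$, the map $w\mapsto-w$ is a bijection $I_H(T)\to I_D(T)$. Theorem 2.1 and (1) give $\nu_D(R_T^H1)=\nu({\rm AC}\,R_T^H1)$. Applying this to $\rho$ and using (5) yields
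$$\sum_\psi\psi(1)\nu_D(\psi)=\sum_{\psi\text{ real}}\psi(1).$$
Here $\iota$ fixes every unipotent character, so $\nu_D$ vanishes on the nonreal ones. It must therefore equal 1 on all the real ones.

**Case (d).** Here $\nu_D(\psi_1\boxtimes\psi_2)=\langle\psi_1,{}^\iota\bar\psi_2\rangle\in\{0,1\}$. Take $f=\rho$.

**Case (c).** Let $H_0$ be one of the $2a$ simple factors. The finite group is $H_0^{F_0^2}$, and $\iota$ acts on it as the Frobenius map $F_0=\iota F^a$. Indicators of this kind were studied by Kawanaka [Ka]. We derive the values needed.

The isomorphic factors $H_0$ and $\iota H_0$ come from the same simple factor of $G^*$. So their diagrams are components of a proper subdiagram of one extended Dynkin diagram. Outside type $A$, this allows only $C_b\times C_b\subset C_n$ and $D_b\times D_b\subset D_n$. In the latter case $F_0$ acts by a signed permutation, which excludes triality. Thus $F_0^2$ is split.

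Apply Theorem 2.1 to $H_0\times H_0$, with Frobenius map $(x,y)\mapsto(F_0y,F_0x)$ and the coset of the swap. No element of this coset negates a root. Writing $R_x=R_{T_x}^{H_0}1$ for $x\in W=W(H_0)$, we get
$$\nu_D(R_x)=\#\{y\in W:\ yF_0(y)=x\}.$$
For $E\in{\rm Irr}(W)$, put $R_E=|W|^{-1}\sum_xE(x)R_x$. Then
$$\nu_D(R_E)=|W|^{-1}\sum_yE(yF_0(y)).$$
This is 1 if $E$ is $F_0$-stable and 0 otherwise, since all representations of $W$ and $W\rtimes\langle F_0\rangle$ are real.

Take $f=\sum_ER_E$. In type $A$, and for degenerate symbols in type $D$, we have $\psi=R_E$ and both assertions follow.

Any other family has the following description [L2, 4.5, 4.6, 4.23]. There is a set $Z$ of size $N$ with a subset $M$ of size $d$. In type $C$ we have $N=2d+1$ and put $c=1$. In type $D$ we have $N=2d$, put $c=2$, and identify subsets with their complements.

The characters $\psi_A$ of the family are indexed by the subsets $A\subset Z$ with $|A|\equiv d\pmod 2$. The Weyl group characters, all $F_0$-stable, are indexed by the subsets $E$ with $|E|=d$. Finally,
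$$\langle\psi_A,R_E\rangle=c\,2^{-d}(-1)^{|(A\triangle M)\cap(E\triangle M)|}.$$

Put $Y=A\triangle M$ and $|Y|=2i$. Double counting over all subsets of sizes $d$ and $2i$ gives
$$\binom N{2i}\sum_{|E|=d}(-1)^{|Y\cap E|}=\binom Nd\,[x^{2i}](1-x)^d(1+x)^{N-d}=(-1)^i\binom Nd\binom di .$$
With $h=i-|Y\cap M|=(|A|-d)/2$, it follows that
$$\langle f,\psi_A\rangle=(-1)^h\,2^{-d}\binom Nd\binom di\Big/\binom N{2i}.$$
Summing over the family, we obtain
$$\sum_A|\langle f,\psi_A\rangle|=\frac1c\binom Nd=\sum_E\nu_D(R_E)=\sum_A\nu_D(\psi_A)\langle f,\psi_A\rangle .$$
Since $|\nu_D(\psi_A)|\le1$, this forces $\nu_D(\psi_A)=(-1)^h$.

The symbol of $\psi_A$ has defect $|N-2|A||$. So $k(\psi_A)=4h^2-2h$ in type $C$, and $k(\psi_A)=4h^2$ in type $D$. In both cases $(-1)^h=\eta(\psi_A)$. ∎

## 5. Proof of Theorem A and its corollaries

Let $Z(G)$ be connected. By [DM1, Theorem 7.1] and [SV1], we have $\lambda\bar\chi_{s,\psi}=\chi_{zs^{-1},\bar\psi}$. Also $\nu_\lambda(\chi)$ is $\pm1$ if $\chi=\lambda\bar\chi$, and 0 otherwise. This proves the vanishing assertion. For $D\ne\emptyset$, it shows that $\nu_\lambda(\chi_{s,\psi})$ and $\nu_D(\psi)$ vanish for the same $\psi$.

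The Jordan decomposition sends $R_T^G\theta$ to $\varepsilon_G\varepsilon_HR_{T^*}^H1$. Moreover $\theta(\zeta)=\omega_\chi(\zeta)$ is constant on the series. Applying Proposition 3.2 to the function $f$ of Proposition 4.1 gives
$$\sum_\psi\langle f,\psi\rangle\big(\nu_D(\psi)-\kappa\,\nu_\lambda(\chi_{s,\psi})\big)=0.$$
Each summand is either 0 or $2|\langle f,\psi\rangle|$. All summands therefore vanish. Since $\langle f,\psi\rangle\ne0$, we get $\nu_\lambda(\chi_{s,\psi})=\kappa\,\nu_D(\psi)$, as asserted.

For arbitrary $G$, orthogonality gives $\sum_\lambda\nu_\lambda(\tilde\chi)=\nu(\tilde\chi|_{G^F})=c\,\nu(\chi)$. ∎

**Proof of Corollary A1.** Let $1$ and $-1$ have multiplicities $a$ and $b$ as eigenvalues of $s$, with $b=0$ for even $q$. Let $c_+$ and $c_-$ be the sizes of the 2-cores of the corresponding partitions.

These two factors of $H$ are in case (a), with $k=\lfloor c_\pm/2\rfloor$. All other factors are in case (d) or are of type $A$ in case (c). So $\eta(\psi)=(-1)^{\lfloor c_+/2\rfloor+\lfloor c_-/2\rfloor}$. For even $q$ we have $\kappa=1$, and we are done.

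For odd $q$, let $w$ fix the coordinates with eigenvalue $\pm1$ and exchange the others in inverse pairs. Then $r=ab$. Also $\zeta=(-1)^{n-1}I$, and $\det s=(-1)^b$ gives $\omega_\chi(-I)=(-1)^{b(q+1)/2}$. Since $(n-1)b\equiv ab\pmod 2$,
$$\kappa=(-1)^{ab(q+1)/2+ab(q-1)/2}=(-1)^{ab}=(-1)^{c_+c_-}.$$
Finally, $c_+c_-+\lfloor c_+/2\rfloor+\lfloor c_-/2\rfloor\equiv\lfloor(c_++c_-)/2\rfloor\pmod 2$. ∎

**Proof of Corollary A2.** Let $\tilde\chi=\chi_{s,\psi}$ lie above the real character $\chi$. Its restriction is multiplicity-free [L3]. If $\nu_\lambda(\tilde\chi)\ne0$, the corresponding bilinear form restricts nondegenerately to $\chi$. Hence $\nu(\chi)=\nu_\lambda(\tilde\chi)$ for every such $\lambda$.

Some such $\lambda$ exists, so $\bar\psi={}^h\psi$ for some $h\in\tilde G^{*F}$ normalizing $H$. Each simple factor of $\tilde G^*$ contains at most one exceptional factor of $H$. So $h$ stabilizes the exceptional factors and fixes their unipotent characters. Unipotent characters of the other factors are real. Thus $\psi$ is real.

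Now take $w$ acting as $-1$ on the roots, and put $z=s\,w(s)\in Z(\tilde G^*)^{\circ F}$. Then $r=0$, and $\iota$ is the opposition involution of $H$, which fixes $\psi$. Only cases (a) and (b) occur. Case (a) excludes ${}^2A_n$ ($n\ge2$) and ${}^2E_6$, so $\eta(\psi)=1$. Theorem A gives $\nu(\chi)=\omega_\chi(\zeta)$. ∎

## 6. Proof of Theorem B

We use three known facts. Write $\mu_n$ for the group of $n$-th roots of unity.

**(S1)** The Schur index $m_K(\chi)$ divides the multiplicity of $\chi$ in any virtual representation over $K$. The index $m(\chi)$ is the least common multiple of the local indices. These divide 2 at the places $2$ and $\infty$, and divide $\ell-1$ at an odd prime $\ell$ [Y].

**(S2)** We have $\mu_{m(\chi)}\subset\mathbb Q(\chi)$. If a Galois automorphism sends $\chi$ to $\chi\circ\delta$ for a group automorphism $\delta$, then it fixes $\mu_{m(\chi)}$ pointwise. This follows from the Benard–Schacher theorem [BS], because $\delta$ preserves local invariants.

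**(S3)** Unipotent characters have Schur index at most 2. See [Ge2, §1], and [O3] for the last case.

For a set $\varpi$ of primes, let $f^\circ$ equal $f$ on $\varpi'$-elements and 0 elsewhere. The following variant of the Brauer–Witt argument transfers bounds on Schur indices along congruences.

**Lemma 6.1.** *Let $t\notin\varpi$ be a prime and $K$ a number field. Let $\chi_0,\xi,f$ be $K$-valued virtual characters of a finite group $\Gamma$. Suppose that:*

- *$\chi_0^\circ=\xi^\circ$;*
- *$\langle f^\circ,\xi\rangle$ is a unit of $\mathbb Z_{(t)}$;*
- *every constituent of $\xi$ has Schur index with $t$-part at most 2.*

*Then $m_K(\chi)$ has $t$-part at most 2 for some constituent $\chi$ of $\chi_0$.*

*Proof.* By Brauer's characterization of characters, $f^\circ$ is a $\mathbb Z_{(t)}$-combination of irreducible characters. By Solomon's induction theorem, $1_\Gamma$ is a $\mathbb Z_{(t)}$-combination of characters ${\rm Ind}_E^\Gamma1$, where each $E$ is an extension of a cyclic normal $t'$-subgroup by a $t$-group.

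Such an $E$ has a normal Hall $\varpi$-subgroup. Let $E'$ be a complement. The characters ${\rm Ind}_{E'}^E\phi$, for $\phi\in{\rm Irr}(E')$, form a basis of the class functions supported on $\varpi'$-elements. This basis is dual to the inflations of the $\phi$. So the coefficients of $f^\circ|_E$ in it lie in $\mathbb Z_{(t)}$ and are constant on Galois orbits over $K$.

Thus $f^\circ$ is a $\mathbb Z_{(t)}$-combination of characters $\Theta={\rm Ind}_{E'}^\Gamma{\rm Tr}_{K(\phi)/K}\phi$, with $E'$ a $\varpi'$-group. For one of them,
$$\langle\Theta,\chi_0\rangle=\langle\Theta,\xi\rangle=[K(\phi):K]\,\langle\phi,\xi|_{E'}\rangle$$
is prime to $t$.

For some $a$ prime to $t$, the virtual character $2a\xi$ is realizable over $K$. So $m_K(\phi)$ divides $2a\langle\phi,\xi|_{E'}\rangle$. Hence $2b\Theta$ is realizable over $K$ for some $b$ prime to $t$. Some constituent of $\chi_0$ has multiplicity prime to $t$ in $\Theta$, and (S1) applies. ∎

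We now prove Theorem B, assuming until Step 5 that $F$ is a Frobenius map. Let $\chi$ lie in the Lusztig series $\mathcal E(G^F,s)$. Put $H=C_{G^*}(s)^\circ$, and let $n$ be the order of $s$. Choose a regular embedding $G\subset\tilde G$ and a character $\tilde\chi$ above $\chi$, with unipotent label $\psi$.

### Step 1: reduction to $E_7$ and $E_8$

Suppose all simple factors of $H$ have type $A$, $B$, $C$ or $D$. Then $\tilde\chi$ is determined by its Deligne–Lusztig multiplicities [DM1, §6]. The pinned automorphism of $\tilde G$ that acts as $-w_0$ on the root datum sends $R_T\theta$ to $R_T\theta^{-1}$. It therefore sends $\tilde\chi$ to its complex conjugate. So $\bar\chi$ is conjugate to $\chi$ under an automorphism, and (S2) gives $m(\chi)\le2$. Compare [Go2].

If $H=G^*$, then $\chi$ is a unipotent character times a linear character with values in $\mathbb Q(\chi)$, and (S3) applies.

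In the remaining cases, either $G$ has type $E_7$ and $H=E_6T_1$, or $G$ has type $E_8$ and $H$ is one of
$$E_6T_2,\quad E_6A_1T_1,\quad E_7T_1,\quad E_6A_2,\quad E_7A_1 .$$
Here $T_i$ is a central torus of dimension $i$. All these $H$ are Levi subgroups except the last two, where $n=3$ and $n=2$ respectively. The centralizer of $s$ is connected unless $G$ is simply connected of type $E_7$ and $n=2$.

The group $N_{G^*}(H)/H$ acts on $Z(H)$ through $\pm1$, except that it acts on $T_2$ as $W(G_2)$. In every case $s$ is conjugate to $s^{-1}$, and $N_{G^*}(H)^F$ fixes every unipotent character of $H^F$.

Let $\chi_0=\tilde\chi|_{G^F}$ and $K=\mathbb Q(\chi_0)\subset\mathbb Q(\chi)$. If $H$ is a Levi subgroup with dual $L$, then
$$\chi_0=\pm R_L^G(\hat s\pi),\tag{6}$$
where $\hat s$ is the linear character defined by $s$, and $\pi$ is the unipotent character corresponding to $\psi$.

Let $\gamma$ be a Galois automorphism acting on $\mu_n$ by the $j$-th power. The Jordan decomposition is Galois equivariant [SV2]. Together with (6) in the simply connected case, this gives
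$$\gamma\text{ fixes }K\iff \gamma\text{ fixes }\psi\text{ and }s^j\text{ is conjugate to }s.\tag{7}$$
Thus $\mathbb Q(\psi)\subset K\subset\mathbb Q(\mu_n)^+\mathbb Q(\psi)$, where $+$ denotes the maximal real subfield. By (S2), $\mu_{m(\chi)}\subset K$.

Suppose that the $t$-part of $m(\chi)$ exceeds 2 for some prime $t$. Put $t_0=t$ for odd $t$, and $t_0=4$ for $t=2$. Then $\mu_{t_0}\subset K$, so $\psi$ is not real.

By the classification of unipotent characters and their fields [L2, Ge1], there are two possibilities. Either $\psi$ has cuspidal support $E_6$ or ${}^2E_6$ and field $\mathbb Q(\sqrt{-3})$, or it has cuspidal support $E_7$ and field $\mathbb Q(\sqrt{-q})$. For all these characters, [L1] gives
$$\langle\psi,R_{T^*}^H1\rangle=\pm1\quad\text{for a Coxeter torus }T^*\text{ of }H.\tag{8}$$
The next three steps derive a contradiction.

### Step 2: $n$ is a power of $t$, or $H$ is not a Levi subgroup

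If $H=E_6A_2$, then $K=\mathbb Q(\sqrt{-3})$, so $t=3=n$. Thus either $n$ is a power of $t$, or $H=E_7A_1$ and $n=2$.

If $t=2$, then $\psi$ has cuspidal support $E_7$, because $\sqrt{-1}\notin\mathbb Q(\mu_{2^a})^+(\sqrt{-3})$. In particular, $C_{G^*}(s)$ is connected throughout this step.

We claim that if $j\equiv1\pmod{t_0}$ and $s^j$ is conjugate to $s$, then $s^j=s$. This is clear for $n=2$. For $t=2$ it follows from $s^j=s^{\pm1}$.

For odd $t$, the map $s\mapsto s^j$ has $t$-power order. If it is nontrivial, then $t=3$ and it is induced by an element $x\in W(G_2)$ of order 3. Since $1+x+x^2=0$ on $T_2$, the order $n$ divides $1+j+j^2\equiv3\pmod9$. So $n\le3$ and $s^j=s$. This proves the claim.

By (7) and the claim, $\mu_n\subset K$. By (S1), there is a prime $\ell\equiv1\pmod{t_0}$ such that $t_0$ divides $m_{\mathbb Q_\ell}(\chi)$.

Suppose $\ell\ne p$. By (8), $\chi$ has multiplicity $\pm1$ in some $R_T^G\theta$ with $\theta$ of order $n$. This virtual character is realized over $\mathbb Q_\ell(\mu_n)\subset\mathbb Q_\ell(\chi)$ by $\ell$-adic cohomology. So the local index is 1, a contradiction.

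Suppose $\ell=p$. Then $q\equiv1\pmod{t_0}$. As $G$ is split, $s^q$ is conjugate to $s$, and the claim gives $s^q=s$. Hence $H$ contains a split maximal torus.

The cuspidal support of $\psi$ therefore lies on a split Levi subgroup $M^*$ of $G^*$, of type $E_6$ or $E_7$, with $s\in Z(M^*)$. By compatibility of the Jordan decomposition with Harish-Chandra induction [GM2, §4.7], $\chi$ occurs in $R_M^G(\hat s\pi_0)$ for a cuspidal unipotent character $\pi_0$ with field $\mathbb Q(\psi)$.

Its multiplicity is a character degree of the relative Weyl group of $M^*$ in $H$. That group is abelian unless $H=E_6A_2$, when it is $S_3$ and $t=3$. So the multiplicity is prime to $t$. By (S3), $2R_M^G(\hat s\pi_0)$ is realizable over $K$. This contradicts (S1).

Steps 1 and 2 have now proved, for every prime $t$:

> $(*)$ If $s'$ is a semisimple $t$-element, then every character in $\mathcal E(G^F,s')$ has Schur index with $t$-part at most 2.

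### Step 3: a congruence

We may assume that (6) holds and that $s$ differs from its $t$-part $s_t$. Let $\varpi$ be the set of primes other than $t$ that divide $n$. Put
$$H_1=C_{G^*}(s_t),\qquad \xi=\pm R_L^G(\hat s_t\pi),$$
with the same sign as in (6).

The group $H_1$ is connected. This needs checking only for $G$ of type $E_7$ and $t=2$. In that case $\sqrt{-1}\in\mathbb Q(\mu_n)^+(\sqrt{-3})$ forces $12\mid n$, so $s_t$ has order at least 4.

Since $p\notin\varpi$, the character formula shows that $R_L^G$ commutes with $f\mapsto f^\circ$. Hence $\chi_0^\circ=\xi^\circ$. The constituents of $\xi$ lie in $\mathcal E(G^F,s_t)$, so $(*)$ applies to them.

Also $\xi$ is $K$-valued. By (7), a Galois automorphism over $K$ sends $\hat s_t\pi$ to an $N_G(L)^F$-conjugate. For $q>2$, the map $R_L^G$ is independent of the parabolic subgroup [BM], so $\xi$ is fixed. For $q=2$ we have $n\in\{3,7\}$, so $s_t=1$ and $\hat s_t\pi=\pi$ is itself fixed.

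### Step 4: a test function

Let $\mathcal F$ be the family of $\psi$. There is a family $\mathcal F_1$ of $H_1$ with the following property: inducing from $W(H)$ to $W(H_1)$ and keeping only the $\mathcal F_1$-part gives a bijection between the Weyl group characters of the two families.

Indeed, after tensoring with the sign character if necessary, $\mathcal F$ is trivial on any type $A$ factor. On the exceptional factor it is the five-element family with $a$-value 7 in $E_6$ or $E_7$, or the two-element family with $a$-value 11 in $E_7$. Truncated induction carries these families bijectively along $E_6\subset E_7\subset E_8$ [L2, 4.11–4.13]. On type $A$ factors it sends the trivial character to the trivial character.

Write ${\rm pr}$ for projection onto the unipotent characters of a family. This projection preserves uniform functions. By the bijection, $J={\rm pr}_{\mathcal F_1}R_H^{H_1}$ sends the uniform almost characters of $\mathcal F$ to distinct uniform almost characters of $\mathcal F_1$, up to roots of unity. So $J$ is an isometry on the uniform functions in $\mathcal F$.

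With $T^*$ as in (8), the uniform virtual character $g_1=J({\rm pr}_{\mathcal F}R_{T^*}^H1)$ therefore satisfies
$$\langle g_1,R_H^{H_1}\psi\rangle=\langle R_{T^*}^H1,\psi\rangle=\pm1 .$$
Here we used that Lusztig induction commutes with uniform projection.

Let $\Lambda$ be the lattice of uniform virtual characters in $\mathbb Z\mathcal E(G^F,s_t)$. The Jordan decomposition [L2, L3] carries $g_1$ to an element $g\in\Lambda$ with $\langle g,\xi\rangle=\pm1$. All elements of $\Lambda$ are $K$-valued. This is because Galois automorphisms over $K$ preserve the class of $s_t$, and $N_{G^*}(H_1)^F$ fixes every unipotent character of $H_1^F$.

Let $Af$ be the projection of $f^\circ$ to the series of $s_t$. The operator $A$ preserves $\Lambda\otimes\mathbb Z_{(t)}$. If $(T,\theta)$ belongs to this series, then
$$(R_T^G\theta)^\circ=|T^F|_\varpi^{-1}\sum_{\theta'}R_T^G(\theta\theta'),$$
where $\theta'$ runs over the characters of $T^F$ of $\varpi$-order. Only the term $\theta'=1$ lies in the series of $s_t$. So the eigenvalues of $A$ are the units $|T^F|_\varpi^{-1}$, and $A$ is invertible on $\Lambda\otimes\mathbb Z_{(t)}$.

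Choose $f\in\Lambda$ with $Af=ag$ and $a$ prime to $t$. Then $\langle f^\circ,\xi\rangle=\pm a$, and Lemma 6.1 applies. The constituents of $\chi_0$ are conjugate under automorphisms, and $K\subset\mathbb Q(\chi)$. So the $t$-part of $m(\chi)$ is at most 2. This is the required contradiction.

### Step 5: Suzuki and Ree groups

For ${}^2B_2$ and ${}^2G_2$ all Schur indices are 1 [Go1].

For ${}^2F_4$, every Deligne–Lusztig character is real because $-1\in W$. So (S2) handles the uniform irreducible characters, and (S3) handles the unipotent ones. The remaining characters have the form (6), with $L$ of type ${}^2B_2$ and $\pi$ cuspidal.

Their fields lie in $\mathbb Q(\mu_n)^+(\sqrt{-1})$ with $n$ odd. By (S2), only $t=2$ needs to be considered, and then $s_t=1$. The character $\pi$ satisfies (8). Truncated induction maps the three-element family of $W(B_2)$ bijectively to the family of $W(F_4)$ with $a$-value 1. So Steps 3 and 4 apply, with (S3) in place of $(*)$. This completes the proof of Theorem B. ∎

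## References

- [BS] M. Benard, M. Schacher, The Schur subgroup II, *J. Algebra* 22 (1972).
- [BM] C. Bonnafé, J. Michel, Computational proof of the Mackey formula for $q>2$, *J. Algebra* 327 (2011).
- [DL] P. Deligne, G. Lusztig, Representations of reductive groups over finite fields, *Ann. of Math.* 103 (1976).
- [DM1] F. Digne, J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, *Astérisque* 181–182 (1990).
- [DM2] F. Digne, J. Michel, *Representations of Finite Groups of Lie Type*, Cambridge, 1991.
- [Ge1] M. Geck, Character values, Schur indices and character sheaves, *Represent. Theory* 7 (2003).
- [Ge2] M. Geck, On the Schur indices of cuspidal unipotent characters, arXiv:math/0306267.
- [GM1] M. Geck, G. Malle, Frobenius–Schur indicators of unipotent characters and the twisted involution module, *Represent. Theory* 17 (2013).
- [GM2] M. Geck, G. Malle, *The Character Theory of Finite Groups of Lie Type*, Cambridge, 2020.
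- [Go1] R. Gow, Schur indices of some groups of Lie type, *J. Algebra* 42 (1976).
- [Go2] R. Gow, On the Schur indices of characters of finite classical groups, *J. London Math. Soc.* 24 (1981).
- [Go3] R. Gow, Real representations of the finite orthogonal and symplectic groups of odd characteristic, *J. Algebra* 96 (1985).
- [Ka] N. Kawanaka, On subfield symmetric spaces over a finite field, *Osaka J. Math.* 28 (1991).
- [LS] R. Langlands, D. Shelstad, On the definition of transfer factors, *Math. Ann.* 278 (1987).
- [L1] G. Lusztig, Coxeter orbits and eigenspaces of Frobenius, *Invent. Math.* 38 (1976).
- [L2] G. Lusztig, *Characters of Reductive Groups over a Finite Field*, Princeton, 1984.
- [L3] G. Lusztig, On the representations of reductive groups with disconnected centre, *Astérisque* 168 (1988).
- [L4] G. Lusztig, Symmetric spaces over a finite field, in *The Grothendieck Festschrift III*, 1990.
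- [L5] G. Lusztig, Rationality properties of unipotent representations, *J. Algebra* 258 (2002).
- [LV] G. Lusztig, D. Vogan, Hecke algebras and involutions in Weyl groups, arXiv:1109.4606.
- [O1] Z. Ohmori, The Schur indices of the cuspidal unipotent characters of the finite unitary groups, *Proc. Japan Acad. Ser. A* 72 (1996).
- [O2] Z. Ohmori, On the upper bounds of the Schur indices of simple finite groups of Lie type, *Proc. Japan Acad. Ser. A* 72 (1996).
- [O3] J. Ohmori, Rationality of certain cuspidal unipotent representations in crystalline cohomology groups, *Hokkaido Math. J.* 35 (2006).
- [P] D. Prasad, On the self-dual representations of finite groups of Lie type, *J. Algebra* 210 (1998).
- [SV1] B. Srinivasan, C. R. Vinroot, Jordan decomposition and real-valued characters of finite reductive groups with connected center, arXiv:1408.1910.
- [SV2] B. Srinivasan, C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, arXiv:1808.07116.
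- [ThV] N. Thiem, C. R. Vinroot, On the characteristic map of finite unitary groups, *Adv. Math.* 210 (2007).
- [TrV] S. Trefethen, C. R. Vinroot, A computational approach to the Frobenius–Schur indicators of finite exceptional groups, arXiv:1905.09379.
- [T1] A. Turull, The Schur index of projective characters of symmetric and alternating groups, *Ann. of Math.* 135 (1992).
- [T2] A. Turull, The Schur indices of the irreducible characters of the special linear groups, *J. Algebra* 235 (2001).
- [V1] C. R. Vinroot, Duality, central characters, and real-valued characters of finite groups of Lie type, *Osaka J. Math.* 47 (2010).
- [V2] C. R. Vinroot, Totally orthogonal finite simple groups, arXiv:1811.05343.
- [Y] T. Yamada, *The Schur Subgroup of the Brauer Group*, Lecture Notes in Math. 397, 1974.
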